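\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ix}[1]{\langle#1\rangle}

\begin{document}

\title[Uniqueness and non-uniqueness in critical mixed-norm spaces]{Unconditional uniqueness and its failure for the Navier-Stokes equations in critical mixed-norm Lebesgue spaces}
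\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier-Stokes equations in the mixed-norm spaces $L_{p_1\cdots p_n}(\bR^n)$ with finite exponents and $1/p_1+\cdots+1/p_n=1$. Phan proved existence, and uniqueness in an auxiliary class, when all $p_k>2$. We treat all such exponents and show that weak solutions which are continuous in time with values in the space are unique if and only if $n\geq3$. For $n\geq 3$ this follows from a local regularity theorem for distributional solutions that are only square integrable. For $n=2$ every initial datum has infinitely many solutions. In particular, the unforced planar equations have arbitrarily small non-zero mild solutions in $C(\bR,L_2(\bR^2))$ with compact support in time. This answers in the negative the question of unconditional uniqueness in $L_2(\bR^2)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

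This paper decides, for each critical mixed-norm Lebesgue space with finite exponents, whether weak solutions of the Navier-Stokes equations are unique in that space. For $n\geq2$, the problem is
\begin{equation}\label{NS}
\left\{
\begin{array}{cccl}
u_t-\Delta u+\dv(u\otimes u)+\nabla P&=&0&\quad\text{in }\bR^n\times(0,T),\\
\dv u&=&0&\quad\text{in }\bR^n\times(0,T),\\
u(\cdot,0)&=&a_0&\quad\text{in }\bR^n,
\end{array}\right.
\end{equation}
with velocity $u$, pressure $P$ and a divergence-free datum $a_0$.

We first recall what is known. Kato \cite{Kato} solved \eqref{NS} in $L_n(\bR^n)$, globally in time for small data and locally for large data. His theory was extended to larger scale-invariant spaces, among them Besov spaces \cite{Cannone} and $\mathrm{BMO}^{-1}$ \cite{KT}. Phan \cite{Phan} developed it in the mixed-norm spaces $L_p=L_{p_1\cdots p_n}(\bR^n)$, $p=(p_1,\dots,p_n)$, which are normed by
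\[
\norm{f}_p=\Big\|\cdots\big\|\,\norm{f}_{L_{p_1}(dx_1)}\big\|_{L_{p_2}(dx_2)}\cdots\Big\|_{L_{p_n}(dx_n)}.
\]
This norm is invariant under $f\mapsto\lambda f(\lambda\,\cdot)$ exactly when
\begin{equation}\label{crit}
\ix{p}:=\frac1{p_1}+\cdots+\frac1{p_n}=1.
\end{equation}
The main theorem of \cite{Phan} assumes \eqref{crit} and $2<p_k<\infty$ for all $k$, which excludes $n=2$. It gives a solution in $C([0,T),L_p)$ that is unique in a class defined by additional weighted bounds on $u$ and $D_xu$.

Uniqueness without such additional bounds is called unconditional. In $C([0,T),L_n)$ with $n\geq3$ it is due to Furioli, Lemari\'e-Rieusset and Terraneo \cite{FLT}; see also Lions and Masmoudi \cite{LM}. It extends to the closure of the test functions in critical Morrey spaces whose local integrability exponent exceeds $2$ \cite{FLT,LR-Morrey}. Such a space contains $L_p$ if all $p_k>2$. Lemari\'e-Rieusset \cite{LR-Chemin} and May (see \cite{May}) treat solutions in $C([0,T],B^{-1}_{\infty,\infty})$ that also belong to $L_\alpha((0,T),L_\beta)$ with $\alpha>2$ and $\beta\geq n$. These results do not cover $L_p$ when some $p_k\leq2$. In the opposite direction, Fujii \cite{Fujii1} and Cheskidov and Hou \cite{CH} showed that unconditional uniqueness fails in critical Besov spaces of negative order, for singular solutions that need not be locally square integrable.

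In the plane the question has been open even for $p=(2,2)$. Uniqueness in $C([0,T),L_2)$ is sometimes quoted as a consequence of \cite{FLT}, for instance in the introduction of \cite{CL}. However, that argument needs $n\geq3$, and the problem is stated as open in \cite[Section 1]{CH} and, on the torus, in \cite[Section 1]{LR-steady}. On the two-dimensional torus, Lemari\'e-Rieusset \cite{LR-steady} proved uniqueness in the smaller Lorentz class $C([0,T),L_{2,1})$, and Cheskidov and Luo \cite{CL} proved non-uniqueness in the supercritical classes $C([0,T],L_s)$, $s<2$. The closest result at the critical exponent is due to Fujii \cite{Fujii2}. He constructed an external force in $\dot H^{-2}(\bR^2)$ for which the stationary equations have two small solutions in $L_2(\bR^2)$, and he obtained the analogous statement in $\dot B^0_{2,s}$ for all $s>1$. There the force is defined from the two solutions, so the unforced problem is not covered.

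We now fix the terminology. A \emph{weak solution} in an open set $U\subset\bR^{n+1}$ is a divergence-free field $u\in L_{2,\mathrm{loc}}(U)$ such that
\[
\iint u\cdot(\phi_t+\Delta\phi)+(u\otimes u):D_x\phi\;dx\,dt=0
\]
for all divergence-free $\phi\in C_c^\infty(U)$. An \emph{$L_p$-solution} of \eqref{NS} on $[0,T)$ is a weak solution in $\bR^n\times(0,T)$ that belongs to $C([0,T),L_p)$ and satisfies $u(0)=a_0$. Nothing is assumed about the gradient, the pressure or the energy. With $\bP$ the Helmholtz-Leray projection, a solution is \emph{mild} if
\begin{equation}\label{mild}
u(t)=e^{t\Delta}a_0-\int_0^te^{(t-\tau)\Delta}\bP\dv(u\otimes u)(\tau)\,d\tau .
\end{equation}
A scalar index in $\norm{\cdot}_s$ refers to the usual Lebesgue norm. Let $(\Delta_j)_{j\geq0}$ be an inhomogeneous Littlewood-Paley decomposition, with low-frequency block $\Delta_0$. For $1<s\leq2$ we write $\cB_s=B^{2/s-1}_{s,s}(\bR^2)$, so that
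\[
\norm{f}_{\cB_s}=\Big(\sum_{j\geq0}\big(2^{j(\frac2s-1)}\norm{\Delta_jf}_s\big)^s\Big)^{1/s},\qquad \cB_2=L_2(\bR^2).
\]

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq2$, let $p\in(1,\infty)^n$ satisfy \eqref{crit}, and let $a_0\in L_p$ be divergence-free.
\begin{itemize}
\item[(i)] There are $T\in(0,\infty]$ and a mild $L_p$-solution $u$ on $[0,T)$ such that
\[
\sup_{0<t<T}\Big[\norm{u(t)}_p+t^{\frac12}\norm{D_xu(t)}_p+t^{\frac{1-\ix q}2}\norm{u(t)}_q\Big]\leq N(n,p,q)\norm{a_0}_p
\]
whenever $p_k\leq q_k\leq\infty$ for all $k$. There is $\lambda_0=\lambda_0(n,p)>0$ such that one can take $T=\infty$ if $\norm{a_0}_p\leq\lambda_0$.
\item[(ii)] If $n\geq3$, then on any interval $[0,T)$ the problem \eqref{NS} has at most one $L_p$-solution.
\item[(iii)] Let $n=2$, let $u$ and $T$ be as in \textup{(i)}, and let $0<t_0<t_1<T$. There is a sequence of mild $L_p$-solutions $u^{(l)}\neq u$ on $[0,T)$ such that $u^{(l)}(t)=u(t)$ for $t\notin(t_0,t_1)$ and
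\[
u^{(l)}-u\to0\quad\text{in }C([t_0,t_1],L_p\cap\cB_s)\quad\text{for every }s\in(1,2].
\]
\end{itemize}
\end{theorem}

The case $a_0=0$ deserves a separate statement.

\begin{corollary}\label{cor}
For every $\epsilon>0$, the unforced Navier-Stokes equations in $\bR^2$ have a non-zero weak and mild solution $u\in C(\bR,L_2(\bR^2))$ with compact support in time and with $\sup_t\norm{u(t)}_2\leq\epsilon$. It is also continuous with values in the Lorentz space $L_{2,s}(\bR^2)$ for every $s>1$.
\end{corollary}

\begin{remark}
We add three comments on the scope of Theorem \ref{main}.
\begin{itemize}
\item[(a)] The new content is in (ii) and (iii). Assertion (i) removes the restriction $p_k>2$ from \cite{Phan}, but it needs only a small change in the arguments of \cite{Kato,Phan}.
\item[(b)] If all $p_k\geq2$, as for $p=(2,4,4)$, local square integrability is automatic. Otherwise it is the usual requirement that gives $u\otimes u$ a meaning. It is not assumed to be uniform as $|x|\to\infty$ or as $t\to0$.
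\item[(c)] The solutions in Corollary \ref{cor} violate the energy inequality, so there is no conflict with the uniqueness of Leray solutions in the plane. The range $s>1$ complements the uniqueness for $s=1$ proved on the torus in \cite{LR-steady}.
\end{itemize}
\end{remark}

To prove (ii), we interpolate an $L_1$ smoothing estimate with the mixed-norm bound. This raises the integrability of $u$ above $2$, and it is here that $n\geq3$ is used. A pointwise argument of the type introduced by Hedberg \cite{Hedberg} then shows that $u$ is bounded.

To prove (iii), we iterate on a Reynolds stress, as in convex integration \cite{BV,CL}. The use of a concentrated block that visits the support of the stress, and matches it only on time average, comes from Bru\`e, Colombo and Kumar \cite{BCK}. Balancing the viscous term at one scale against interactions at finer scales is an idea of \cite{LR-steady,CP,Fujii1}, and amplitudes of order $1/i$ at the $i$-th scale occur in \cite{Fujii2}. What is different here is that no step cancels the stress. We concentrate a stress of $L_1$ norm $\eta$ and add the solution of the resulting \emph{linear} Stokes problem. For a suitable anisotropic profile, the quadratic term of this solution lowers the norm to $\eta-c\eta^2$. After $i$ steps the norm is of order $1/i$. The corrections have comparable size and live at different frequencies, so their sum converges in $L_2$.

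Section \ref{pre} collects the linear estimates. Section \ref{reg} proves the local regularity theorem, and Section \ref{plane} contains the planar construction. Theorem \ref{main} is proved in Section \ref{final}. Constants denoted by $N$ depend only on the dimension and the exponents. Constants denoted by $C$ may depend on further data, as specified where they occur.

\section{Preliminaries on linear estimates in mixed-norm Lebesgue spaces}\label{pre}

This section records three linear facts. We write $k_\rho=\rho^{-n}k(\cdot/\rho)$ for the dilates of a kernel $k$. For $z=(x,t)$ we put $|z|=|x|+|t|^{1/2}$ and $Q_\ell(z)=B_\ell(x)\times(t-\ell^2,t)$.

\subsection{Heat and Stokes kernels in mixed norms}
Young's inequality holds in mixed norms: $\norm{k*f}_q\leq\norm{k}_r\norm{f}_p$ if $1+1/q_i=1/r_i+1/p_i$ for all $i$. See \cite{BP} or \cite[Section 2.1]{Phan}.

\begin{lemma}\label{conv}
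Let $1\leq p_i\leq q_i\leq\infty$ for all $i$, and let $\sigma=\ix p-\ix q$. If $|k(x)|\leq(1+|x|)^{-n-1}$, then $\norm{k_\rho*f}_q\leq N\rho^{-\sigma}\norm f_p$. Moreover,
\[
\norm{e^{t\Delta}f}_q+t^{\frac12}\norm{D_xe^{t\Delta}f}_q+t^{\frac12}\norm{D_xe^{t\Delta}\bP f}_q\leq Nt^{-\frac\sigma2}\norm f_p .
\]
If $p_i<q_i$ for all $i$, then also $\norm{e^{t\Delta}\bP f}_q\leq Nt^{-\sigma/2}\norm f_p$.
\end{lemma}

\begin{proof}
We have $(1+|x|)^{-n-l}\leq\prod_i(1+|x_i|)^{-1-l/n}$. For $l=1$ this function belongs to every $L_r$, and for $l=0$ it belongs to $L_r$ if all $r_i>1$. The kernel of $D_x^le^{\Delta}\bP$ is bounded by $N(1+|x|)^{-n-l}$, see \cite[Chapter 11]{LR-book}. Young's inequality and scaling give all the assertions.
\end{proof}

For a matrix field $F$ that vanishes for $t$ near $-\infty$, let $(\dv F)_i=\sum_j\partial_jF_{ij}$ and
\[
\cK F(t)=\int_{-\infty}^te^{(t-\tau)\Delta}\bP\dv F(\tau)\,d\tau .
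\]
Fields given only on a time interval are extended by zero. Note that $\cK(f\,\mathrm{Id})=0$ for scalar $f$. If $\norm{F(t)}_p$ is locally integrable for some $p$, then $v=\cK F$ is well defined by Lemma \ref{conv}, and it solves the Stokes system in the sense that
\begin{equation}\label{stokes}
\dv v=0,\qquad\iint v\cdot(\phi_t+\Delta\phi)=\iint F:D_x\phi\quad\text{for all divergence-free }\phi\in C_c^\infty .
\end{equation}
In particular, the mild solutions constructed below are weak solutions.

\subsection{A Sobolev embedding in the plane}
The next lemma lets us treat all planar critical exponents at once.

\begin{lemma}\label{embed}
Let $n=2$, $\ix p=1$ and $1<s<\min\{p_1,p_2\}$. Then $\cB_s$ embeds continuously in $L_p$. For $1<s<2$ it also embeds in the Lorentz space $L_{2,s}$.
\end{lemma}

\begin{proof}
Let $\sigma=2/s-1\in(0,1)$. Since $s\leq2$, the space $B^\sigma_{s,s}$ embeds in the Bessel potential space $H^\sigma_s$ \cite[Theorem 6.4.4]{BL}. Hence $|f|\leq N|x|^{\sigma-2}*g$ with $g\geq 0$ and $\norm g_s\leq N\norm f_{\cB_s}$. Put $\sigma_i=1/s-1/p_i\in(0,1)$. Then $\sigma_1+\sigma_2=\sigma$ and $|x|^{\sigma-2}\leq|x_1|^{\sigma_1-1}|x_2|^{\sigma_2-1}$. Minkowski's inequality and the one-dimensional Hardy-Littlewood-Sobolev inequality give
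\[
\norm{f(\cdot,x_2)}_{L_{p_1}(\bR)}\leq N\int_\bR|x_2-y_2|^{\sigma_2-1}\norm{g(\cdot,y_2)}_{L_s(\bR)}\,dy_2 .
\]
The Hardy-Littlewood-Sobolev inequality in $x_2$ now proves the first assertion. The second holds because convolution with $|x|^{\sigma-2}$ maps $L_s$ to $L_{2,s}$ \cite{ONeil}.
\end{proof}

\subsection{Local elimination of the pressure}
Fix a radial $\varphi\in C_c^\infty(B_{1/2})$ with integral one. The function $\varphi-\varphi_2$ is radial and has integral zero. By Newton's theorem it equals $\Delta\psi$ for a radial $\psi\in C_c^\infty(B_1)$. With convolution in $x$, define
\[
v^\rho=(\varphi_\rho-\varphi_{2\rho})*v=\rho^2\Delta(\psi_\rho*v).
\]
For locally integrable $v$ and $b\in2^{\bZ}$, the sum below telescopes, and
\begin{equation}\label{tele}
v=\varphi_{2b}*v+\sum_{\rho\in2^{\bZ},\ \rho\leq b}v^\rho\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{nopressure}
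Let $v$ and $F$ be locally integrable and satisfy \eqref{stokes} in $B_\ell\times(t_0,t_1)$, where $\rho<\ell\leq\infty$. Then, in the sense of distributions in $B_{\ell-\rho}\times(t_0,t_1)$,
\[
(\partial_t-\Delta)v^\rho=\rho^2(\Delta-\nabla\dv)\dv(\psi_\rho*F).
\]
\end{lemma}

\begin{proof}
For any test field $\zeta$, the field $\phi=\rho^2(\Delta-\nabla\dv)(\psi_\rho*\zeta)$ is divergence-free and compactly supported. Insert it in \eqref{stokes} and use $\dv v=0$.
\end{proof}

\section{Local regularity of weak solutions in mixed-norm Lebesgue spaces}\label{reg}

This section proves the estimate behind Theorem \ref{main}(ii). Regularity criteria in mixed norms are known for suitable weak solutions \cite{WWZ}. Here there is no local energy inequality, and the bound does not depend on the $L_2$ norm of the solution. Infinite exponents are allowed.

\begin{theorem}\label{epsreg}
Let $p\in(1,\infty]^n$ satisfy \eqref{crit} and have at least three finite entries. There is $\epsilon_0=\epsilon_0(n,p)>0$ with the following property. If $u\in L_2(Q_\ell(z_0))$ is a weak solution in $Q_\ell(z_0)$ and
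\[
\operatorname*{ess\,sup}_t\norm{(u\,1_{Q_\ell(z_0)})(t)}_p\leq\epsilon\leq\epsilon_0,
\]
then $|u|\leq N\epsilon/\ell$ a.e. in $Q_{\ell/2}(z_0)$.
\end{theorem}

\begin{proof}
We may assume that $\epsilon>0$ and that the cylinder is $Q_1=Q_1(0)$. Extend $u$ by zero, and put $d(z)=\min\{1-|x|,\sqrt{1+t}\}$ for $z\in Q_1$. The numbers $a,b,\rho$ below are powers of $2$.

\smallskip\noindent
\textbf{Step 1: a pointwise estimate.} We claim that for $\rho\leq a$ and a.e. $z\in Q_1$ with $d(z)>2a$,
\begin{equation}\label{point}
|u^\rho(z)|\leq N\int_{Q_{2a}(z)}\frac{\rho^2|u(z')|^2}{(\rho+|z-z'|)^{n+3}}\,dz'+N\epsilon\rho^2a^{-3}.
\end{equation}
Fix $\zeta\in C_c^\infty(B_1\times(-1,1))$ equal to one near the origin. Let $\Gamma$ be the fundamental solution of the heat equation multiplied by $\zeta(x/a,t/a^2)$. Then $(\partial_t-\Delta)\Gamma=\delta_0+\Xi$, where $\Xi$ is smooth and supported in $B_a\times[0,a^2)$. By scaling,
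\[
\norm{\Gamma(t)}_1\leq N,\qquad|D_x^3\Gamma(z)|\leq N|z|^{-n-3},\qquad|D_x^2\Xi|\leq Na^{-n-4}.
\]
On $\{d>2a\}$ we have, with space-time convolutions,
\[
u^\rho=\Gamma*(\partial_t-\Delta)u^\rho-\Xi*u^\rho .
\]
By Lemma \ref{nopressure}, the first term is a sum of convolutions of entries of $u\otimes u$ with kernels $\rho^2D_x^3(\psi_\rho*\Gamma)$. These kernels are supported in $B_{2a}\times[0,a^2)$ and are bounded by $N\rho^2(\rho+|z|)^{-n-3}$. To see the bound, put the derivatives on $\psi_\rho$ if $|z|\leq2\rho$, and on $\Gamma$ otherwise. The second term is $\rho^2(\psi_\rho*\Delta\Xi)*u$, so its modulus is at most $N\rho^2a^{-n-4}\int_{Q_{2a}(z)}|u|$. By H\"older's inequality and \eqref{crit}, the last integral is at most $N\epsilon a^{n+1}$. This proves \eqref{point}.

\smallskip\noindent
\textbf{Step 2: integrability above $2$.} In this step $C$ may depend on $\norm u_{L_2(Q_1)}$. Take $a=1/8$, so that $Q_{3/4}\subset\{d>2a\}$. Integrating \eqref{point} gives
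\[
\norm{u^\rho}_{L_1(Q_{3/4})}\leq C\rho\qquad(\rho\leq1/8).
\]
Let $n_0\geq3$ be the number of finite entries of $p$, and let $\bar p$ be the largest of them. Then $\bar p\geq n_0>2$. Apply Lemma \ref{conv} with $q_i=\bar p$ if $p_i<\infty$ and $q_i=\infty$ otherwise, and then H\"older's inequality on a cube. We get
\[
\norm{u^\rho(t)}_{L_{\bar p}(B_1)}\leq N\epsilon\rho^{n_0/\bar p-1}\quad\text{for a.e. }t.
\]
For $2\leq s<\bar p$, define $\theta$ by $1/s=\theta+(1-\theta)/\bar p$, and note that $s\theta<1$. Interpolation in $x$ and H\"older's inequality in $t$ yield
\[
\norm{u^\rho}_{L_s(Q_{3/4})}\leq C\rho^{\gamma(s)},\qquad\gamma(s)=\theta+(1-\theta)\Big(\frac{n_0}{\bar p}-1\Big)=\frac{n_0}s-1-(n_0-2)\theta .
\]
At $s=2$ we have $\gamma(2)=(n_0-2)(\frac12-\theta)>0$. Fix $s=s(n,p)>2$ with $\gamma(s)>0$. By \eqref{tele}, $u\in L_s(Q_{3/4})$. After rescaling, we may therefore assume that $u\in L_s(Q_1)$, and it suffices to bound $u$ in $Q_{2/3}$.

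\smallskip\noindent
\textbf{Step 3: boundedness.} Let $f=d^2|u|^2$ in $Q_1$ and $f=0$ elsewhere, so that $f\in L_{s/2}(\bR^{n+1})$. Let $\cM$ be the centered maximal operator for the parabolic distance. It is bounded on $L_{s/2}(\bR^{n+1})$ because $s>2$.

Given $z\in Q_1$, choose $a$ with $d(z)/8<a\leq d(z)/4$. Then $d\geq2a$ on $Q_{2a}(z)$, and \eqref{point} implies
\[
|u^\rho(z)|\leq N\rho a^{-2}\big(\cM f(z)+\epsilon\big)\qquad(\rho\leq a).
\]
Also $|\varphi_{2b}*u|\leq N\epsilon/b$ by Lemma \ref{conv}. Hence \eqref{tele} gives, for a.e. $z$ and all $b\leq a$,
\[
f(z)^{1/2}\leq N\Big[\epsilon\,\frac ab+\frac ba\big(\cM f(z)+\epsilon\big)\Big].
\]
Choose $b/a\leq1$ within a factor $2$ of $\epsilon^{1/2}(\cM f(z)+\epsilon)^{-1/2}$. We obtain
\[
f\leq N_1\epsilon\,(\cM f+\epsilon)\qquad\text{a.e.}
\]
Let $g=(f-2N_1\epsilon^2)_+$, so that $\cM f\leq\cM g+2N_1\epsilon^2$. If $2N_1\epsilon_0\leq1$, it follows that $g\leq N_1\epsilon\,\cM g$. Therefore $\norm g_{s/2}\leq N\epsilon_0\norm g_{s/2}<\infty$, and $g=0$ if $\epsilon_0$ is small. Thus $d\,|u|\leq N\epsilon$ a.e. Since $d\geq1/3$ on $Q_{2/3}$, the theorem follows.
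\end{proof}

\section{Removal of a small Reynolds stress in the plane}\label{plane}

This section gives the construction behind Theorem \ref{main}(iii). Here $n=2$, and $I=[t_0,t_1]$ is fixed. Let $\bS$ be the space of trace-free symmetric $2\times2$ matrices with the Frobenius norm. For vectors $v,w$, let $v\odot w\in\bS$ be the trace-free part of $\frac12(v\otimes w+w\otimes v)$. Then $|v\odot w|\leq|v||w|$ and $\cK(v\odot v)=\cK(v\otimes v)$. We write
\[
[F]=\sup_{t}\norm{F(t)}_1 ,
\]
and we denote by $\cC_I$ the set of all $F\in C(\bR,L_1(\bR^2,\bS))$ that vanish for $t\notin I$.

\begin{theorem}\label{remove}
There is an absolute constant $\eta_*>0$ with the following property. Let $v\in C(I,L_\infty)$, let $R\in\cC_I$ satisfy $[R]\leq\eta_*$, and let $\epsilon>0$. Then there is a vector field $w$, vanishing for $t\notin I$ and belonging to $C(\bR,L_1\cap\cB_s)$ for all $s\in(1,2]$, such that
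\[
w=-\cK\big(R+w\odot w+2v\odot w\big),\qquad[w]\leq\epsilon,\qquad\sup_t\norm{w(t)}_{\cB_s}\leq N(s)[R]^{1-\frac1s}.
\]
\end{theorem}

\subsection{The building block}
Define a matrix $M$, a Gaussian probability density $\Phi$ and a time profile $\chi$ by
\[
M=\frac1{\sqrt2}\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\widehat\Phi(\xi)=e^{-\xi_1^2-2\xi_2^2},\qquad\chi(t)=\int_{t-1}^te^{-\tau}1_{\{\tau>0\}}\,d\tau ,
\]
where $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The function $\chi$ is continuous, zero for $t\leq0$ and positive for $t>0$. It satisfies
\[
\chi(t)\leq e^{1-t},\qquad\sum_{k\in\bZ}\chi(t-k)=1,\qquad\int\chi=1.
\]
Let $W=\cK(\chi\Phi M)$. With $\xi^\perp=(-\xi_2,\xi_1)$ we have $\xi^\perp\cdot M\xi=-\sqrt2\,\xi_1\xi_2$. Hence $W(t)=0$ for $t\leq0$, while for $t>0$
\begin{equation}\label{What}
\widehat W(\xi,t)=-i\sqrt2\,\mu(t,|\xi|)\,\widehat\Phi(\xi)\,\frac{\xi_1\xi_2}{|\xi|^2}\,\xi^\perp,\qquad\mu(t,|\xi|)=\int_0^te^{-(t-\tau)|\xi|^2}\chi(\tau)\,d\tau .
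\end{equation}
Here $0<\mu\leq N\exp(-t\min\{|\xi|^2,\frac12\})$. Let $\Pi_\kappa$ be the Fourier multiplier with symbol $1_{\{|\xi|>\kappa\}}$. By Plancherel's theorem, $W\in C(\bR,L_2)$, and for $t\geq0$ and $0<\kappa\leq\frac12$,
\begin{equation}\label{West}
\norm{W(t)}_2\leq\frac N{1+t},\qquad\norm{\Pi_\kappa W(t)}_2\leq Ne^{-\kappa^2t},\qquad\norm{(1-\Pi_\kappa)W(t)}_2\leq N\kappa^2 .
\end{equation}

The stress $a\chi\Phi M$ produces the velocity $aW$. The norm of this stress plus the quadratic term of the velocity is
\[
E(a,t)=\norm{a\chi(t)\Phi M+a^2(W\odot W)(t)}_1\qquad(a\geq0).
\]
The following lemma is the source of the gain in each step.

\begin{lemma}\label{gain}
There are absolute constants $c_0>0$ and $\eta_*\in(0,1]$, with $10c_0\eta_*\leq1$, such that
\[
\sum_{k\in\bZ}E(a_k,t-k)\leq\eta-4c_0\eta^2\qquad\text{for all }t\in\bR,
\]
whenever $0\leq a_k\leq\eta\leq\eta_*$ for all $k$.
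\end{lemma}

\begin{proof}
For $a>0$ write $E(a,t)=a\chi(t)+a^2g_a(t)$, where
\[
g_a(t)=\int_{\bR^2}\frac{|\chi\Phi M+aW\odot W|-\chi\Phi}{a}\,dx .
\]
The function $g_a$ is continuous, and $|g_a(t)|\leq\norm{W(t)}_2^2$. By convexity of the norm, $g_a(t)$ is non-decreasing in $a$. For $t>0$ we have $\chi\Phi>0$ everywhere, and $|M|=1$. Dominated convergence therefore gives
\[
g_a(t)\downarrow g_0(t):=\int M:(W\odot W)\,dx=\frac1{\sqrt2}\int(W_1^2-W_2^2)\,dx\qquad\text{as }a\downarrow0 .
\]
For $t\leq0$ all these functions vanish. By \eqref{What}, for $t>0$,
\[
g_0(t)=\frac{\sqrt2}{(2\pi)^2}\int\mu(t,|\xi|)^2e^{-2|\xi|^2}\frac{\xi_1^2\xi_2^2}{|\xi|^4}\,(\xi_2^2-\xi_1^2)e^{-2\xi_2^2}\,d\xi .
\]
Exchanging $\xi_1$ and $\xi_2$, we may replace $(\xi_2^2-\xi_1^2)e^{-2\xi_2^2}$ by $\frac12(\xi_2^2-\xi_1^2)(e^{-2\xi_2^2}-e^{-2\xi_1^2})$, which is negative a.e. Thus $g_0(t)<0$ for all $t>0$.

Since $g_0$ is continuous, Dini's theorem shows that $g_a\to g_0$ locally uniformly. Moreover, $|g_a(t)|\leq N(1+|t|)^{-2}$ by \eqref{West}. Put $c_0=\frac16\min_{[1,2]}|g_0|$. We can then choose $\eta_*\leq 1$ so small that
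\[
g_{\eta_*}\leq-5c_0\ \text{ on }[1,2],\qquad\sup_t\sum_k\big(g_{\eta_*}(t-k)\big)_+\leq c_0,\qquad10c_0\eta_*\leq\min_{[1,2]}\chi .
\]
Exactly one $k$ satisfies $t-k\in[1,2)$. For this $k$, the function $a\mapsto a\chi(t-k)-5c_0a^2$ is increasing on $[0,\eta_*]$, so
\[
E(a_k,t-k)\leq\eta\chi(t-k)-5c_0\eta^2 .
\]
For every other $k$ we have $E(a_k,t-k)\leq\eta\chi(t-k)+\eta^2(g_{\eta_*}(t-k))_+$. Summing over $k$ proves the lemma.
\end{proof}

\subsection{One step of the iteration}
We now replace a given stress by a succession of small copies of the block.

\begin{lemma}\label{step}
Let $0<\eta\leq\eta_*$, let $R\in\cC_I$ satisfy $[R]\leq\eta$, and let $\epsilon>0$. For every sufficiently large even integer $J$ there is $F\in\cC_I$ such that $w=\cK(F-R)$ belongs to $C(\bR,L_1\cap L_\infty)$, vanishes for $t\notin I$, and satisfies
\begin{equation}\label{step1}
[F+w\odot w]\leq\eta-2c_0\eta^2,\qquad[w]\leq\epsilon .
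\end{equation}
Moreover, with an absolute constant $N$, for all $j\geq0$ and all $t$,
\begin{equation}\label{step2}
2^j\norm{\Delta_jw(t)}_1\leq N\eta,\qquad2^{-j}\norm{\Delta_jw(t)}_\infty\leq N\eta\big(4^{-|j-J|}+\epsilon2^{-j}\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $R(t_0)=R(t_1)=0$, we can fix $\bar R\in C_c^\infty(\bR^2\times(t_0,t_1),\bS)$ with
\[
[\bar R]<\eta,\qquad[R-\bar R]\leq c_0\eta^2 .
\]
Put
\[
m=2^{J/2},\qquad h=1/m,\qquad r=h^2=2^{-J}.
\]
In this proof $N$ is absolute, and $C\geq1$ may depend on $\bar R$, $\eta$ and $I$, but not on $J$. The symbol $o(1)$ denotes a quantity that tends to zero as $J\to\infty$, uniformly in $t$.

\smallskip\noindent
\textbf{Step 1: the concentrated stress.} Let $\Omega$ be a square with sides parallel to the axes that contains the support of $\bar R(t)$ for all $t$. On $\Omega$ consider the density
\[
\nu(x,t)=|\bar R(x,t)|+|\Omega|^{-1}\big(\eta-\norm{\bar R(t)}_1\big).
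\]
It has total mass $\eta$, and $1/C\leq\nu\leq C$. For each $l\in\bZ$, cut $\Omega$ into $m$ vertical strips of equal $\nu(\cdot,lh^2)$-mass. Then cut each strip horizontally into $m$ rectangles of equal mass. All side lengths lie between $h/C$ and $Ch$. Label the rectangles $\Omega_k$, $lm^2\leq k<(l+1)m^2$, strip by strip from left to right. We call these $m^2$ indices the $l$-th sweep.

Let $x_k$ be the center of $\Omega_k$, and let $z_k=(x_k,kr^2)$. For $k$ in the $l$-th sweep, $kr^2$ lies in $I_l=[lh^2,(l+1)h^2)$. For large $m$,
\begin{equation}\label{sep}
|x_k-x_{k'}|\geq h/C\quad\text{if $k\neq k'$ are in the same sweep, or if }0<|k-k'|\leq m .
\end{equation}
The first case holds because the rectangles of one sweep do not overlap. If $|k-k'|\leq m$ and the sweeps differ, then one rectangle is in a rightmost strip and the other is in a leftmost strip.

For $k$ in the $l$-th sweep, define
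\[
A_k=m^2\int_{\Omega_k}\bar R(x,lh^2)\,dx\in\bS .
\]
Since $\Omega_k$ has $\nu$-mass $\eta/m^2$, we have $|A_k|\leq\eta$. Choose a rotation $O_k$ with $A_k=|A_k|O_kMO_k^T$. Write $y_k=O_k^T(x-x_k)/r$ and $\tau_k=t/r^2-k$, and set
\[
S_k=r^{-2}\chi(\tau_k)\Phi(y_k)A_k,\qquad w_k=\cK S_k=r^{-1}|A_k|\,O_kW(y_k,\tau_k).
\]
Only finitely many $A_k$ are non-zero, and all $S_k$ vanish for $t\leq t_0$. Let
\[
S=\sum_kS_k,\qquad H(t)=\int_{-\infty}^te^{(t-\tau)\Delta}(S-\bar R)(\tau)\,d\tau,\qquad\bar w=\cK(S-\bar R)=\bP\dv H .
\]
Since $\sum_k\chi(\tau_k)=1$, we have
\begin{equation}\label{Sbound}
[S]\leq\eta,\qquad|S|\leq N\eta r^{-2}.
\end{equation}
The fields $S$, $H$ and $\bar w$ belong to $C(\bR,L_1\cap L_\infty)$ and vanish for $t\leq t_0$.

\smallskip\noindent
\textbf{Step 2: $S$ is weakly close to $\bar R$.} We show that
\begin{equation}\label{Hsmall}
[H]\leq Ch^{1/2}.
\end{equation}
Let $\phi:\bR^3\to\bS$ satisfy $|\phi|\leq1$ and have Lipschitz constant at most $\Lambda$, where $\Lambda\geq1$. We have $\iint S_k=r^2A_k$, and $\chi\Phi$ has finite first moments. Hence
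\[
\Big|\iint\phi:S_k-r^2\phi(z_k):A_k\Big|\leq N\Lambda r^3 .
\]
For $k$ in the $l$-th sweep, $r^2A_k=h^2\int_{\Omega_k}\bar R(x,lh^2)\,dx$. The set $\Omega_k\times I_l$ contains $z_k$, and it has diameter at most $Ch$ and measure at most $Ch^4$. Therefore
\[
\Big|r^2\phi(z_k):A_k-\iint_{\Omega_k\times I_l}\phi:\bar R\Big|\leq C\Lambda h^5 .
\]
At most $Ch^{-4}$ indices contribute, so $|\iint\phi:(S-\bar R)|\leq C\Lambda h$.

Now fix $t$ and $f:\bR^2\to\bS$ with $\norm f_\infty\leq1$. Take $\phi(\tau)=\zeta(\tau)e^{(t-\tau)\Delta}f$, where $\zeta=1$ for $\tau\leq t-2h^{1/2}$, $\zeta=0$ for $\tau\geq t-h^{1/2}$, and $\zeta$ is linear in between. We may take $\Lambda=Nh^{-1/2}$. Using $[S-\bar R]\leq2\eta$ on the remaining time interval, we find
\[
\Big|\int H(t):f\,dx\Big|\leq Ch^{1/2}+4\eta h^{1/2}.
\]
This proves \eqref{Hsmall}.

\smallskip\noindent
\textbf{Step 3: frequency estimates.} Let $Q$ be a parabolic cylinder of radius $\ell$. Its time interval meets at most $2+\ell^2/h^2$ of the intervals $I_l$. By \eqref{sep}, the number of points $z_k$ in $Q$ is at most
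\[
(2+\ell^2/h^2)(1+C\ell/h)^2\leq N+C\ell^4/h^4 .
\]
Let $\Phi^*\geq\Phi$ be a fixed radial Gaussian, and let $\Theta(x,t)=r^{-4}\chi(t/r^2)\Phi^*(x/r)$. Then $\iint\Theta=N$ and $|S(z)|\leq\eta r^2\sum_k\Theta(z-z_k)$. Since $r^2=h^4$,
\[
\iint_Q|S|\leq\eta r^2\iint\Theta(z)\,\#\{k:z_k\in Q-z\}\,dz\leq N\eta r^2+C\ell^4 .
\]
Together with \eqref{Sbound} and $|\bar R|\leq C$, this gives
\begin{equation}\label{morrey}
\iint_Q|S-\bar R|\leq N\eta\min\{r^2,\ell^4r^{-2}\}+C\ell^4 .
\end{equation}

Let $\lambda=2^j$. For $j\geq1$, the symbol of $\Delta_je^{t\Delta}\bP\dv$ is smooth and supported in an annulus of radius comparable to $\lambda$. Integration by parts bounds its kernel by $N\lambda^3e^{-\lambda^2t/N}(1+\lambda|x|)^{-3}$. It follows that $\norm{\Delta_j\bar w(t)}_1\leq N\eta/\lambda$. Covering space-time by cylinders of radius $1/\lambda$ and using \eqref{morrey}, we also get
\[
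\lambda^{-1}\norm{\Delta_j\bar w(t)}_\infty\leq N\eta\min\{(r\lambda)^2,(r\lambda)^{-2}\}+C\lambda^{-2}=N\eta4^{-|j-J|}+C\lambda^{-2}.
\]
On the other hand, for all $j\geq0$, the kernel of $\Delta_j\bP\dv$ has $L_1$ norm at most $N\lambda$ and $L_\infty$ norm at most $N\lambda^3$. For $j=0$, this is seen by writing the operator as $(\Delta_0e^{-\Delta})(e^\Delta\bP\dv)$. Thus \eqref{Hsmall} gives
\[
\norm{\Delta_j\bar w(t)}_1\leq C\lambda h^{1/2},\qquad\lambda^{-1}\norm{\Delta_j\bar w(t)}_\infty\leq C\lambda^2h^{1/2}.
\]
Note that $\min\{\lambda^{-2},\lambda^2h^{1/2}\}\leq h^{1/8}\lambda^{-1}$. We conclude that, for large $J$ and all $j\geq0$,
\begin{equation}\label{freq}
2^j\norm{\Delta_j\bar w(t)}_1\leq N\eta,\qquad2^{-j}\norm{\Delta_j\bar w(t)}_\infty\leq N\eta4^{-|j-J|}+Ch^{1/8}2^{-j},
\end{equation}
and that
\begin{equation}\label{wsmall}
[\bar w]\leq\sum_{j\geq0}\min\{N\eta2^{-j},C2^jh^{1/2}\}=o(1).
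\end{equation}

\smallskip\noindent
\textbf{Step 4: the blocks decouple.} We claim that
\begin{equation}\label{decouple}
\Big[\bar w\odot\bar w-\sum_kw_k\odot w_k\Big]=o(1).
\end{equation}
Fix $\kappa\in(0,\frac12]$. Write $\Pi=\Pi_{\kappa/r}$, $U_k=\Pi w_k$ and $U=\sum_kU_k$. Then
\[
\bar w-U=(1-\Pi)\bar w-\Pi\cK\bar R .
\]
Interpolating the two bounds in \eqref{freq} gives $\norm{\Delta_j\bar w}_2\leq N2^{-|j-J|}+Ch^{1/16}2^{-j/2}$. Only the indices with $2^j\leq N\kappa2^J$ contribute to $(1-\Pi)\bar w$. Also, by Plancherel's theorem, $\norm{\Pi\cK\bar R}_2\leq N(r/\kappa)\sup_t\norm{\bar R(t)}_2$. Hence
\begin{equation}\label{dec1}
\norm{\bar w-U}_2\leq N\kappa+o(1).
\end{equation}

We have $w_k=U_k=0$ when $\tau_k\leq0$. When $\tau_k>0$, \eqref{West} and scaling give
\[
\norm{w_k}_2\leq\frac N{1+\tau_k},\qquad\norm{U_k}_2\leq Ne^{-\kappa^2\tau_k},
\]
and
\[
\norm{w_k-U_k}_2\leq N\min\Big\{\kappa^2,\frac1{1+\tau_k}\Big\}\leq\frac{N\kappa}{(1+\tau_k)^{1/2}}.
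\]
The numbers $\tau_k$ are spaced one unit apart, and $\norm{U_k}_2\leq\norm{w_k}_2$. Consequently,
\begin{equation}\label{dec2}
\sum_k\norm{U_k}_2^2\leq N,\qquad\sum_k\norm{w_k\odot w_k-U_k\odot U_k}_1\leq N\kappa .
\end{equation}

Next we show that
\begin{equation}\label{dec3}
\sum_{k\neq k'}\int|U_k||U_{k'}|\,dx=o(1).
\end{equation}
Fix $L\geq1$. The pairs with $\max\{\tau_k,\tau_{k'}\}>L$ contribute at most $N\kappa^{-4}e^{-\kappa^2L}$. At most $(L+1)^2$ other pairs contribute, and they satisfy $|k-k'|\leq L$. For these pairs and $m\geq L$, \eqref{sep} gives $|x_k-x_{k'}|/r\geq m/C$. So at each $x$ one of $|y_k|$, $|y_{k'}|$ is at least $m/(2C)$, and
\[
\int|U_k||U_{k'}|\,dx\leq N\sup_{0\leq\tau\leq L}\norm{\Pi_\kappa W(\tau)}_{L_2(\{|y|\geq m/(2C)\})}.
\]
The right-hand side is $o(1)$, because $\{\Pi_\kappa W(\tau):0\leq\tau\leq L\}$ is compact in $L_2$. Letting $J\to\infty$ and then $L\to\infty$ proves \eqref{dec3}.

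By \eqref{dec2} and \eqref{dec3}, $\norm U_2\leq N+o(1)$. Combining \eqref{dec1}--\eqref{dec3}, we see that the left-hand side of \eqref{decouple} is at most $N\kappa+o(1)$. It does not depend on $\kappa$, so \eqref{decouple} follows.

\smallskip\noindent
\textbf{Step 5: conclusion.} Fix a smooth function $\theta:\bR\to[0,1]$, independent of $J$, that equals one on the time support of $\bar R$ and vanishes for $t\geq t_1$. Put
\[
w=\theta\bar w,\qquad F=\theta S+\theta'H+R-\bar R .
\]
Then $F\in\cC_I$, and $w$ vanishes for $t\notin I$. Since $(\partial_t-\Delta)(\theta H)=F-R$, we have $w=\cK(F-R)$. In two dimensions, the change of variables $x\mapsto y_k$ gives
\[
\norm{\theta S_k+\theta^2w_k\odot w_k}_1=E(\theta|A_k|,\tau_k).
\]
Hence Lemma \ref{gain}, \eqref{Hsmall} and \eqref{decouple} yield
\[
[F+w\odot w]\leq\eta-4c_0\eta^2+[R-\bar R]+o(1)\leq\eta-3c_0\eta^2+o(1).
\]
For large $J$, this estimate and \eqref{wsmall} give \eqref{step1}, and \eqref{freq} gives \eqref{step2}.
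\end{proof}

\subsection{Convergence of the iteration}
It remains to repeat Lemma \ref{step} and to sum the corrections.

\begin{proof}[Proof of Theorem \ref{remove}]
We may assume that $R\neq0$ and $\epsilon\leq1$. Put
\[
\eta_0=[R],\qquad\eta_{i+1}=\eta_i-c_0\eta_i^2 .
\]
These numbers are positive and decrease to zero. For $1<s\leq2$,
\begin{equation}\label{etasum}
\sum_{i\geq0}\eta_i^s=\frac1{c_0}\sum_{i\geq0}\eta_i^{s-2}(\eta_i-\eta_{i+1})\leq\frac1{c_0}\int_0^{\eta_0}y^{s-2}\,dy=\frac{\eta_0^{s-1}}{c_0(s-1)}.
\end{equation}
We construct $R_i\in\cC_I$, and $V_i\in C(\bR,L_1\cap L_\infty)$ vanishing for $t\notin I$, such that
\begin{equation}\label{induct}
V_i=\cK\big(R_i-R-V_i\odot V_i-2v\odot V_i\big),\qquad[R_i]\leq\eta_i .
\end{equation}
Start with $V_0=0$ and $R_0=R$. Given $V_i$ and $R_i$, choose $\epsilon_i\in(0,2^{-i-1}\epsilon]$ with
\[
2\epsilon_i\sup_{t\in I}\norm{(v+V_i)(t)}_\infty\leq c_0\eta_i^2 .
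\]
Apply Lemma \ref{step} to $R_i$, $\eta_i$ and $\epsilon_i$, with an integer $J_i$ larger than all the previous ones. Call the resulting fields $F_i$ and $w^{(i)}$, and set
\[
V_{i+1}=V_i+w^{(i)},\qquad R_{i+1}=F_i+w^{(i)}\odot w^{(i)}+2(v+V_i)\odot w^{(i)} .
\]
Adding $w^{(i)}=\cK(F_i-R_i)$ to the identity in \eqref{induct} gives that identity for $i+1$. By \eqref{step1}, $[R_{i+1}]\leq\eta_i-2c_0\eta_i^2+c_0\eta_i^2=\eta_{i+1}$. This completes the induction, which does not depend on $s$.

Let $1<s\leq2$ and $\gamma=1-1/s$. Interpolating the bounds \eqref{step2}, we get
\[
2^{j(\frac2s-1)}\norm{\Delta_jw^{(i)}(t)}_s\leq N\eta_i\big(4^{-\gamma|j-J_i|}+2^{-\gamma i}2^{-\gamma j}\big).
\]
This bound is summable in $j$ and uniform in $t$, and each $\Delta_jw^{(i)}$ is continuous in $L_s$. Hence $w^{(i)}\in C(\bR,\cB_s)$. Now sum over $i_1\leq i\leq i_2$ and take the $\ell_s$ norm in $j$. The integers $J_i$ are distinct, so Young's inequality on $\bZ$ applies to the first term. H\"older's inequality in $i$ applies to the second. We obtain
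\[
\sup_t\Big\|\sum_{i=i_1}^{i_2}w^{(i)}(t)\Big\|_{\cB_s}\leq N(s)\Big(\sum_{i=i_1}^{i_2}\eta_i^s\Big)^{1/s}.
\]
By \eqref{etasum} and $\sum_i[w^{(i)}]\leq\epsilon$, the sequence $V_i$ converges in $L_1\cap\cB_s$, uniformly in $t$. Its limit $w$ satisfies the stated bounds. The case $s=2$ shows that $[V_i\odot V_i-w\odot w]\to0$. Also $[v\odot(V_i-w)]\to0$ and $[R_i]\to0$. Since $[\cK F]\leq N|I|^{1/2}[F]$ for $F\in\cC_I$, we can pass to the limit in \eqref{induct}.
\end{proof}

\section{The Cauchy problem in critical mixed-norm Lebesgue spaces}\label{final}

This section combines the preceding results. We use the standard fixed point lemma, recalled for instance in \cite[Section 3]{Phan}. If $\G$ is a bilinear map on a Banach space with norm at most $N_2$, and if $4N_2\norm{u_0}<1$, then $u=u_0+\G(u,u)$ has a solution with $\norm u\leq2\norm{u_0}$.

\begin{proof}[Proof of Theorem \ref{main}]
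We begin with (i). Fix $\delta\in(0,1)$ with $1+\delta\leq\min_kp_k$. Note that $\ix{p/\delta}=\delta$ and $\ix{p/(1+\delta)}=1+\delta$. Let $\cX_T$ be the Banach space of divergence-free $u\in C((0,T),L_{p/\delta}\cap L_\infty)$ with $D_xu\in C((0,T),L_p)$ such that
\[
\norm u_{\cX_T}=\sup_{0<t<T}\Big[t^{\frac{1-\delta}2}\norm{u(t)}_{p/\delta}+t^{\frac12}\norm{u(t)}_\infty+t^{\frac12}\norm{D_xu(t)}_p\Big]<\infty
\]
and $\norm u_{\cX_t}\to0$ as $t\to0$. Let $u_0(t)=e^{t\Delta}a_0$. By Lemma \ref{conv} and the density of $C_c^\infty$ in $L_p$, we have $u_0\in\cX_\infty\cap C([0,\infty),L_p)$ and $\norm{u_0}_{\cX_\infty}\leq N_1\norm{a_0}_p$.

Put $\G(u,v)=-\cK(v\otimes u)$, and note that $\dv(v\otimes u)=(u\cdot\nabla)v$. For $0<\tau<t$, H\"older's inequality gives
\[
\norm{(v\otimes u)(\tau)}_{p/\delta}+\norm{(u\cdot\nabla)v(\tau)}_{p/(1+\delta)}\leq N\tau^{\frac\delta2-1}X,\qquad X=\norm u_{\cX_t}\norm v_{\cX_t}.
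\]
We use the first term for the $L_{p/\delta}$ and $L_\infty$ norms, and the second for the $L_p$ norms. By Lemma \ref{conv},
\begin{align*}
\norm{\G(u,v)(t)}_{p/\delta}&\leq NX\int_0^t(t-\tau)^{-\frac12}\tau^{\frac\delta2-1}\,d\tau\leq NXt^{\frac{\delta-1}2},\\
\norm{\G(u,v)(t)}_\infty+\norm{D_x\G(u,v)(t)}_p&\leq NX\int_0^t(t-\tau)^{-\frac{1+\delta}2}\tau^{\frac\delta2-1}\,d\tau\leq NXt^{-\frac12},\\
\norm{\G(u,v)(t)}_p&\leq NX\int_0^t(t-\tau)^{-\frac\delta2}\tau^{\frac\delta2-1}\,d\tau\leq NX .
\end{align*}
Continuity in these norms for $t>0$ follows from the substitution $\tau=t\tau'$ and dominated convergence. Since $X\to0$ as $t\to0$, the map $\G$ is bounded on $\cX_T$, with a bound $N_2$ independent of $T$, and $\G(u,v)(t)\to0$ in $L_p$ as $t\to0$.

The condition $4N_2\norm{u_0}_{\cX_T}<1$ holds for small $T$. It holds for $T=\infty$ if $\norm{a_0}_p\leq\lambda_0:=(8N_1N_2)^{-1}$. We obtain a mild $L_p$-solution $u$ with
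\[
\norm u_{\cX_T}\leq\min\{2N_1\norm{a_0}_p,(2N_2)^{-1}\},\qquad\sup_t\norm{u(t)}_p\leq N\norm{a_0}_p .
\]
This includes the estimate in (i) when $\sigma:=1-\ix q$ equals $0$ or $1$. Finally, $\norm{(u\otimes u)(\tau)}_p\leq N\tau^{-1/2}\norm{a_0}_p$. For $0<\sigma<1$, Lemma \ref{conv} therefore gives
\[
\norm{u(t)}_q\leq N\norm{a_0}_p\Big[t^{-\frac\sigma2}+\int_0^t(t-\tau)^{-\frac{1+\sigma}2}\tau^{-\frac12}\,d\tau\Big]\leq Nt^{-\frac\sigma2}\norm{a_0}_p .
\]

\smallskip
Next we prove (ii). Let $u$ be any $L_p$-solution on $[0,T)$, and fix $T'<T$. The set $u([0,T'])$ is compact in $L_p$, bounded functions are dense in $L_p$, and $\norm{1_{B_\ell(x)}}_p\leq2\ell$. Hence
\[
\omega(\ell):=\sup_{x\in\bR^n,\ 0\leq t\leq T'}\norm{u(t)1_{B_\ell(x)}}_p\to0\qquad\text{as }\ell\to0 .
\]
Choose $\ell_0$ with $\omega(\ell_0)\leq\epsilon_0$. For $0<t\leq T'$, apply Theorem \ref{epsreg} in the cylinders $Q_\ell(x,t)$ with $\ell=\min\{\ell_0,\sqrt t/2\}$. These are relatively compact in $\bR^n\times(0,T)$. Using also the continuity of $u$ in $L_p$, we get $\norm{u(t)}_\infty\leq N\omega(\ell)/\ell$. Thus
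\begin{equation}\label{kato}
\sup_{0<t\leq T'}\sqrt t\,\norm{u(t)}_\infty<\infty,\qquad\lim_{t\to0}\sqrt t\,\norm{u(t)}_\infty=0 .
\end{equation}

We check that $u$ is mild. Let $v=u-e^{t\Delta}a_0+\cK(u\otimes u)$. By \eqref{kato} and Lemma \ref{conv}, $v\in C([0,T'],L_p)$ and $v(0)=0$. Moreover, $v$ satisfies \eqref{stokes} with $F=0$ in $\bR^n\times(0,T')$. By Lemmas \ref{conv} and \ref{nopressure}, each $v^\rho$ is a solution of the heat equation in $C([0,T'],L_\infty)$ with zero initial value. So $v^\rho=0$ for all $\rho$. It follows that $\varphi_\rho*v=\varphi_{2^k\rho}*v$, which tends to zero uniformly as $k\to\infty$ by Lemma \ref{conv}. Hence $v=0$, which is \eqref{mild}.

If $\tilde u$ is a second $L_p$-solution with the same datum, then the same conclusions hold for it, and
\[
\norm{(u-\tilde u)(t)}_p\leq N\int_0^t(t-\tau)^{-\frac12}\big(\norm{u(\tau)}_\infty+\norm{\tilde u(\tau)}_\infty\big)\norm{(u-\tilde u)(\tau)}_p\,d\tau .
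\]
Since $\int_0^t(t-\tau)^{-1/2}\tau^{-1/2}d\tau=\pi$, the limit in \eqref{kato} shows that $u=\tilde u$ on some interval $[0,t']$ with $t'>0$. On $[t',T']$ both solutions are bounded. The same inequality then extends the equality to $[0,T']$ in finitely many steps of equal length. As $T'<T$ was arbitrary, (ii) follows.

\smallskip
Finally we prove (iii). Fix a non-zero divergence-free field $b\in C_c^\infty(\bR^2\times(t_0,t_1))$, and let
\[
\Psi=D_xb+(D_xb)^T,\qquad V=\dv\Psi=\Delta b .
\]
Then $\Psi$ takes values in $\bS$, the field $V$ is non-zero and divergence-free, and $V=\cK(\Psi_t-\Delta\Psi)$. For $0<\alpha\leq1$ put
\[
v=u+\alpha V,\qquad R=\alpha(\Psi_t-\Delta\Psi)+2\alpha\,u\odot V+\alpha^2V\odot V .
\]
With $I=[t_0,t_1]$ we have $v\in C(I,L_\infty)$, $R\in\cC_I$ and $[R]\leq C\alpha$, where $C$ is independent of $\alpha$. Since $u$ is mild,
\[
v=e^{t\Delta}a_0-\cK(v\odot v)+\cK R .
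\]
For small $\alpha$, let $w$ be given by Theorem \ref{remove} with $\epsilon=\alpha[V]/2$, and let $u^\alpha=v+w$. Adding the equations for $v$ and $w$ gives
\[
u^\alpha=e^{t\Delta}a_0-\cK(u^\alpha\otimes u^\alpha).
\]
The difference $u^\alpha-u=\alpha V+w$ vanishes for $t\notin(t_0,t_1)$. It is not zero, because $[w]<\alpha[V]$. For every $s\in(1,2]$ it is continuous with values in $\cB_s$, with norm $O(\alpha^{1-1/s})$ as $\alpha\to0$. In particular $u^\alpha$ is locally square integrable. By Lemma \ref{embed}, the difference is also continuous in $L_p$ and tends to zero there, uniformly in $t$. So $u^\alpha$ is a mild $L_p$-solution, and any sequence $\alpha\to0$ gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main}(iii) with $p=(2,2)$ and $a_0=0$, and extend the solutions by zero to $t<0$. The assertion on Lorentz spaces follows from Lemma \ref{embed}, since $L_{2,s}$ increases with $s$.
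\end{proof}

\begin{remark}
The hypothesis of three finite exponents in Theorem \ref{epsreg} is necessary in every dimension. Suppose that $p\in(1,\infty]^n$ satisfies \eqref{crit} and has exactly two finite entries. Take the planar solutions of Theorem \ref{main}(iii) with $a_0=0$ in the two corresponding variables, and regard them as fields on $\bR^n$. They are non-zero weak solutions with $\sup_t\norm{u(t)}_p$ as small as we wish. The estimate of Theorem \ref{epsreg}, with $\ell\to\infty$, would force them to vanish.
\end{remark}

\end{document}
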